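\documentclass[a4paper,oneside,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}
\title{Embedding all binary sequences into site percolation\\ on quasi-transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study which infinite binary sequences can be read along self-avoiding paths in Bernoulli site percolation. On $\Z^d$ with $d\geq3$ and $p\in(p_c,1-p_c)$, Hil\'ario, de Lima, Nolin and Sidoravicius embedded all sequences with long enough runs, and Nolin, Tassion and Teixeira later embedded all sequences. De Lima and Sidoravicius conjectured that the latter conclusion holds on every graph of bounded degree. We prove their conjecture for all quasi-transitive graphs, including the two-dimensional ones, and we disprove it for general graphs. On $\Z^d$, for all $d\geq 3$ and all $p\in(p_c,1-p_c)$, we also show that almost surely there is a single vertex from which every sequence can be embedded.
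\end{abstract}

\section{Introduction}

\noindent{\bf 1.1. Statement of the results.} Let $G=(V,E)$ be an infinite connected graph of bounded degree, and let $p_c=p_c(G)$ be its site percolation threshold. Under $\PP_p$, the states $\omega_v\in\{0,1\}$ of the vertices are independent, and equal $1$ with probability $p$. Put $\Xi=\{0,1\}^{\{1,2,\dots\}}$. A self-avoiding path $v_0,v_1,\dots$ \emph{reads} the sequence $(\omega_{v_1},\omega_{v_2},\dots)$, and we then say that this sequence is \emph{embedded from} $v_0$. Let $S_v\subset\Xi$ be the set of sequences embedded from $v$, and put
\[
S_F:=\bigcup_{v\in F}S_v\quad(F\subset V),\qquad S_\infty:=S_V.
\]
For questions of measurability, see \cite[Prop.~2]{BK}.

For $G=\Z^d$ and $p=1/2$, Benjamini and Kesten \cite{BK} proved that a.s.\ $S_\infty=\Xi$ if $d\geq10$, and that a.s.\ $S_v=\Xi$ for some $v$ if $d\geq40$. For $d\geq3$ and $p\in(p_c,1-p_c)$, Hil\'ario, de Lima, Nolin and Sidoravicius \cite{HLNS} found $M=M(p)$ such that $S_\infty$ a.s.\ contains every \emph{$M$-stretched} sequence, that is, every sequence whose runs have at least $M$ digits. Nolin, Tassion and Teixeira removed the condition on the runs.

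\begin{theorem}[\cite{NTT}]\label{thm:NTT}
Let $G=\Z^d$, $d\geq3$, and $p\in(p_c,1-p_c)$. Then $\PP_p(S_\infty=\Xi)=1$. The same holds in a slab whose thickness is large enough in terms of $p$. Moreover, $\PP_p(S_{[-m,m]^d}\neq\Xi)\leq e^{-cm^{d-1}}$ for some $c>0$.
\end{theorem}

De Lima and Sidoravicius conjectured that $S_\infty=\Xi$ a.s.\ on every graph of bounded degree, whenever $p_c<p<1-p_c$. This is part II~c) of the classification conjecture in \cite{HLNS}, where the endpoints of the interval are printed in reverse order. Our main result proves it for \emph{quasi-transitive} graphs, those whose automorphism group has finitely many orbits on $V$.

For $W\subset V$, let $\partial W$ be the set of vertices outside $W$ that have a neighbor in $W$. For finite $F$, let
\[
\Phi(F):=\min\{|\partial W| : F\subset W,\ W\text{ finite}\}.
\]

\begin{theorem}\label{thm:main}
Let $G$ be quasi-transitive and $p\in(p_c,1-p_c)$. Then
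\[
\PP_p(S_\infty=\Xi)=1.
\]
If moreover $G$ does not have quadratic volume growth, there are $c,C\in(0,\infty)$ such that for every finite $F\subset V$,
\begin{equation}\label{eq:rate}
2^{-\Phi(F)}\leq\PP_p(S_F\neq\Xi)\leq Ce^{-c\,\Phi(F)}.
\end{equation}
\end{theorem}

On $\Z^d$, we extend the second result of Benjamini and Kesten from $d\geq40$ to all $d\geq3$, and to the whole interval.

\begin{theorem}\label{thm:single}
Let $G=\Z^d$, $d\geq3$, and $p\in(p_c,1-p_c)$. Then $\PP_p(S_0=\Xi)>0$, and
\[
\PP_p(S_v=\Xi\text{ for some }v)=1.
\]
\end{theorem}

Without quasi-transitivity the conjecture fails, even for stretched sequences.

\begin{theorem}\label{thm:counter}
For every $\eps\in(0,1)$, there is a connected graph of bounded degree with $p_c\leq\eps$ on which, for every configuration $\omega$ and every $M$, some $M$-stretched sequence is not in $S_\infty$.
\end{theorem}

\noindent\emph{Remark 1.} The interval is optimal. Outside $[p_c,1-p_c]$ one of the two constant sequences is missing, and this is also so at the endpoints whenever there is no infinite cluster at $p_c$.

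\medskip
\noindent\emph{Remark 2.} Theorem \ref{thm:main} applies to each slab $\Z^2\times\{0,\dots,k\}^{d-2}$, down to the threshold of that slab. On $\Z^d$, \eqref{eq:rate} extends the estimate of Theorem \ref{thm:NTT} from boxes to arbitrary sets.

\medskip
\noindent{\bf 1.2. Comments and open problems.} Kesten, Sidoravicius and Zhang embedded all sequences in the close-packed graph of $\Z^2$ \cite{KSZ2}, and almost all sequences in the critical triangular lattice \cite{KSZ1}. Both proofs depend on the particular lattice. For graphs with long edges, see \cite{CG,GLS} and the references there.

The closest work to ours is \cite{NTT}. From it we take the plan of treating one sequence by Wierman's coupling \cite{W} and then summing over finite words. Our other main tool is the supercritical sharpness theorem of Diskin, Easo, Ramanan Radhakrishnan, Sudakov and Tassion \cite{DERST}. It is stated for bond percolation on transitive graphs, so we adapt their proof to our setting in Section \ref{sec:sharp}. When the growth is at least cubic, these tools show that a breadth-first search for a given sequence first falls behind at step $n$ with probability at most $Ce^{-cn^2}$. This beats the number $2^n$ of words, and no renormalization is needed.

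For quadratic growth the corresponding probability is only exponentially small in $n$, at a rate that may be too low. We therefore use the index in the sequence as a third dimension. The path is built from local moves, each of which depends on a short piece of the sequence. For every such piece, the moves fail at very few places. Detours let us control when the path arrives as well as where, so the path can follow any member of a two-parameter family of curves in space-time. One of these curves avoids all the failures. This averaging is in the spirit of the unpredictable paths of \cite{BPP}.

\medskip
\noindent\emph{Open problem 1.} Does the second assertion of Theorem \ref{thm:single} hold on every quasi-transitive graph?

\medskip
\noindent\emph{Open problem 2.} Does \eqref{eq:rate} hold for quadratic growth?

\section{Proof of Theorem \ref{thm:main}}

\subsection{Preliminaries}

The constants $c,C\in(0,\infty)$ depend only on the graph and the percolation parameters, and may change from line to line. We write $B_r(v)$ for balls in $G$, and $\overline W=W\cup\partial W$. We use three facts about a quasi-transitive graph.
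\begin{itemize}
\item[(G1)] Either $|B_n(v)|\geq cn^3$ for all $n$, or $|B_n(v)|$ is of exact order $n$ or $n^2$. This follows from the theorems of Gromov and Trofimov; see \cite{T} and \cite[Section 5]{Woess}.
\item[(G2)] If $|B_n(v)|\geq cn^D$ for all $n$, there is $c_0>0$ such that $|\partial W|\geq c_0|W|^{1-1/D}$ for all finite $W$ \cite{CS,SC}. The same bound then holds for $\Phi(W)$.
\item[(G3)] If the growth is quadratic, some group of automorphisms isomorphic to $\Z^2$ has finitely many orbits on $V$ \cite{ST}.
\end{itemize}
With linear growth, infinitely many spheres have bounded size, so $p_c=1$ and there is nothing to prove.

Fix $q$ with $p_c<q<\min(p,1-p)$. Let $(U_v)_{v\in V}$ be independent uniform \emph{labels} in $[0,1]$, with law $\PP$, and let $\omega_v=1$ exactly when $U_v\leq p$. A vertex is \emph{$s$-open} if its label is at most $s$. Put $U^1_v=U_v$ and $U^0_v=1-U_v$, so that $U^a_v\leq q$ implies $\omega_v=a$.

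An \emph{exploration} grows a forest from a finite set $F$ of roots, where each root $f$ carries a sequence $\xi^f$. At each step, using only what it has seen, it picks an unexamined vertex $v\notin F$ and a neighbor of $v$ in the forest, called its parent. If the parent has depth $t$ in the tree of $f$, the exploration \emph{examines} $v$ by revealing
\[
\widetilde U_v:=U_v^a,\qquad\text{where }a=\xi^f_{t+1}.
\]
If $\widetilde U_v\leq q$, then $v$ may be attached to its parent, at once or later. For vertices that are never examined, put $\widetilde U_v=U_v$. The following is a form of Wierman's coupling.

\begin{lemma}\label{lem:coupling}
Every branch from a root $f$ reads an initial segment of $\xi^f$. If the number of steps is bounded, the labels $(\widetilde U_v)_{v\in V}$ are independent and uniform.
\end{lemma}

\begin{proof}
The first claim holds by construction. For the second, the map $u\mapsto1-u$ preserves the uniform law, and whether it is applied to $U_v$ is decided before $U_v$ is revealed.
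\end{proof}

The \emph{breadth-first} exploration in $D\subset V$ with threshold $s\leq q$ works in rounds. Each round examines all unexamined vertices of $D\setminus F$ adjacent to the forest, choosing parents by a fixed rule, and then attaches those with $\widetilde U_v\leq s$.

We next need two estimates for ordinary percolation. Let $A_n$ be the set of endpoints of paths of length at most $n$ that start in $F$ and whose other vertices are open. Thus $A_0=F$. Put $\C_F=\bigcup_nA_n$. We assume only that
\begin{equation}\label{eq:U}
\lim_{r\to\infty}\ \inf_{v\in V}\ \PP_s\big(B_r(v)\text{ meets an infinite open cluster}\big)=1\quad\text{for all }s>p_c.
\end{equation}
This holds on every quasi-transitive graph, since the infimum is then over finitely many orbits.

\begin{lemma}\label{lem:sharp}
Assume \eqref{eq:U}, and let $s\in(p_c,1)$. For all finite $F$ and all $h\geq0$,
\[
\PP_s\big(|\C_F|<\infty,\ \Phi(\C_F)\geq h\big)\leq Ce^{-ch}.
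\]
\end{lemma}

This is the site version of \cite[Theorem 2]{DERST}, and it is proved in Section \ref{sec:sharp}. The next lemma follows by closing a small boundary, as in proofs of anchored isoperimetry \cite{Pete}.

\begin{lemma}\label{lem:growth}
Assume \eqref{eq:U}, and let $s\in(p_c,1)$. There is $a>0$ such that for all finite $F$ and all $n,h\geq0$,
\[
\PP_s\big(\Phi(A_n)\geq h,\ |A_{n+1}|-|A_n|<ah\big)\leq Ce^{-ch}.
\]
\end{lemma}

\begin{proof}
Let $Z=\partial A_n\setminus\partial A_{n-1}$, with $A_{-1}=\emptyset$. Given $A_0,\dots,A_n$, the vertices of $Z$ are independently open with probability $s$, and the open ones form $A_{n+1}\setminus A_n$. If all of them are closed, then $\C_F=A_n$. By Lemma \ref{lem:sharp}, for a small $\gamma>0$,
\[
\PP_s\big(\Phi(A_n)\geq h,\ |Z|\leq\gamma h\big)\leq(1-s)^{-\gamma h}Ce^{-ch}\leq Ce^{-ch/2}.
\]
If $|Z|>\gamma h$, then by Chernoff's bound $Z$ has fewer than $s\gamma h/2$ open vertices with conditional probability at most $e^{-s\gamma h/8}$. Take $a=s\gamma/2$.
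\end{proof}

\subsection{Graphs of at least cubic growth}

We allow each root to carry a prefix, which will be useful for Theorem \ref{thm:single}.

\begin{lemma}\label{lem:cubic}
Assume \eqref{eq:U}, and that $\Phi(W)\geq c_0|W|^{2/3}$ for all finite $W$. Let $p\in(p_c,1-p_c)$. Let $F\neq\emptyset$ be finite, and let $(u_f)_{f\in F}$ be finite, possibly empty, binary words. Then
\[
\PP_p\big(\text{for all }\xi\in\Xi\text{ there is }f\in F\text{ with }u_f\xi\in S_f\big)\geq1-Ce^{-c\,\Phi(F)},
\]
where $u_f\xi$ denotes concatenation, and $c,C$ do not depend on $F$ or $(u_f)$.
\end{lemma}

\begin{proof}
For each $\xi$, run the breadth-first exploration in $V$ with threshold $q$ and sequences $\xi^f=u_f\xi$. Let $A_n^\xi$ be the vertex set of the forest after $n$ rounds. It depends on $\xi$ only through $\xi_1,\dots,\xi_n$. By Lemma \ref{lem:coupling}, $(A^\xi_n)_{n\geq0}$ has the law of $(A_n)_{n\geq0}$ under $\PP_q$.

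Take $a$ from Lemma \ref{lem:growth} with $s=q$, let $\eps=\min(1,ac_0/7)$, and set
\[
m_n=\eps^3(n+1)^3,\qquad h_n=\max\big\{\Phi(F),\,c_0\eps^2(n+1)^2\big\}.
\]
Then $|A_0^\xi|\geq m_0$ and $m_{n+1}-m_n\leq7\eps^3(n+1)^2\leq ah_n$. Also, $|A_n^\xi|\geq m_n$ implies $\Phi(A_n^\xi)\geq h_n$. By Lemma \ref{lem:growth},
\[
\PP\big(\exists\,\xi,\ \exists\,n:\ |A^\xi_n|\geq m_n,\ |A^\xi_{n+1}|<m_{n+1}\big)\leq\sum_{n\geq0}2^{n+1}Ce^{-ch_n}\leq C'e^{-c\,\Phi(F)/2}.
\]
Outside this event the forest is infinite for every $\xi$, so it has an infinite branch.
\end{proof}

Suppose that $G$ is quasi-transitive with at least cubic growth. By (G2), Lemma \ref{lem:cubic} with empty prefixes gives the upper bound in \eqref{eq:rate}. Letting $F\uparrow V$ gives $\PP_p(S_\infty=\Xi)=1$. For the lower bound, take a finite $W\supset F$ with $|\partial W|=\Phi(F)$. With probability at least $2^{-\Phi(F)}$, all of $\partial W$ carries the more likely digit, and then the opposite constant sequence is not in $S_F$.

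\subsection{Block argument for quadratic growth}

In the rest of Section 2, $G$ is quasi-transitive with quadratic growth. By (G2), $\Phi(W)\geq c_0|W|^{1/2}$.

The action of $\Z^2$ in (G3) is free. Indeed, if $g\neq0$ fixed a vertex, a nonzero multiple of $g$ would fix pointwise a ball that meets every orbit. By commutativity it would then fix all of $V$, which is impossible. Choose orbit representatives $f$, and set $\pi(g\cdot f)=\lfloor g/k\rfloor$ coordinatewise, for a large fixed $k$. The map $\pi=(x,y):V\to\Z^2$ has the following properties.
\begin{itemize}
\item Its fibers are finite and nonempty, and each translation of $\Z^2$ is induced by an automorphism of $G$.
\item Adjacent vertices $u,v$ satisfy $\|\pi(u)-\pi(v)\|_\infty\leq1$.
\item There is $\kappa$ such that $\|\pi(u)-\pi(v)\|_\infty\leq1$ implies $u\in B_\kappa(v)$.
\end{itemize}
Distances in $\Z^2$ are measured with $\|\cdot\|_\infty$. Let $\Lambda_L(z)=\{v:\|\pi(v)-z\|_\infty\leq L\}$ and $\Lambda_L=\Lambda_L(0)$.

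\begin{definition}
Let $p_c<s<s'<1$ and $L\geq2$. A vertex is \emph{large} if its $s$-open cluster has at least $L$ vertices. A point $z\in\Z^2$ is \emph{$(s,s',L)$-good} if:
\begin{itemize}
\item[(i)] $\Lambda_{L-1}(z)$ contains a large vertex,
\item[(ii)] any two large vertices of $\Lambda_L(z)$ are joined by an $s'$-open path in $\Lambda_{4L}(z)$.
\end{itemize}
\end{definition}

Good points can be chained. If all points of a nearest-neighbor path $\Gamma$ in $\Z^2$ are good, then all large vertices of $\bigcup_{z\in\Gamma}\Lambda_L(z)$ are joined by $s'$-open paths in $\bigcup_{z\in\Gamma}\Lambda_{4L}(z)$.

For bond percolation on transitive graphs, a stronger form of the next lemma is proved in \cite{CMT}. We give a direct proof, merging clusters by sprinkling as in \cite{BT}.

\begin{lemma}\label{lem:good}
For all large $L$, a given point is $(s,s',L)$-good with probability at least $1-e^{-L^c}$.
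\end{lemma}

\begin{proof}
Take $z=0$. Lemma \ref{lem:sharp} with $F=\Lambda_{r-1}$ gives
\begin{equation}\label{eq:hit}
\PP(\Lambda_r\text{ meets no infinite $s$-open cluster})\leq Ce^{-cr},
\end{equation}
which takes care of (i). For (ii), let $r=\lfloor\delta\log L\rfloor$, where $\delta>0$ is so small that $(s'-s)^{\kappa(2r+1)}\geq L^{-1/4}$ for large $L$. Let $\rho=\lceil L^\beta\rceil$, where $\beta\in(0,1/4)$ is so small that $\rho^2$ times the bound in \eqref{eq:hit} tends to $0$. Call a vertex \emph{heavy} if its $s$-open cluster has at least $\rho$ vertices. Large vertices are heavy. Each of the three steps below fails with probability at most $e^{-L^c}$.

\emph{Step 1: there are few clusters.} Apply Lemmas \ref{lem:sharp} and \ref{lem:growth} with $F=\{v\}$, and sum over $v\in\Lambda_{3L}$, $n<L$ and integers $h\geq c_0\sqrt\rho$. A heavy vertex has $|A_\rho|\geq\rho$. So we may assume that every heavy $v\in\Lambda_{3L}$ has an infinite cluster and satisfies
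\[
|A_{n+1}|\geq|A_n|+ac_0|A_n|^{1/2}\qquad(\rho\leq n<L).
\]
Then $|A_L|\geq cL^2$, while $A_L\subset\Lambda_{4L}$. Let $\mathcal K$ be the family of $s$-open clusters of the subgraph $\Lambda_{4L}$ that contain a heavy vertex of $\Lambda_{3L}$. We conclude that $|\mathcal K|\leq C$.

\emph{Step 2: there are many covered circuits.} Call $z\in\Z^2$ \emph{covered} if $\Lambda_r(z)$ contains a heavy vertex. Tile $\Z^2$ by squares of side $\rho$, and call a square \emph{bad} if it has an uncovered point. This event depends only on labels above the $2\rho$-neighborhood of the square, and its probability tends to $0$. By Peierls' argument, for large $L$, a given square starts a self-avoiding $*$-path of $n$ bad squares with probability at most $2^{-n}$. (A $*$-path may take diagonal steps.)

Put $m=\lfloor\sqrt L\rfloor$, and consider the annuli
\[
\{z: L+3jm<\|z\|_\infty\leq L+(3j+1)m\},\qquad 0\leq j<m/4.
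\]
A $*$-path of uncovered points across one of them gives a $*$-path of at least $cL^{1/4}$ bad squares. By planar duality, we may thus assume that each annulus contains a nearest-neighbor circuit of covered points around the origin.

\emph{Step 3: sprinkling.} Condition on the set of $s$-open vertices, which determines the events in Steps 1 and 2. Split $\mathcal K$ into two classes, each containing a heavy vertex of $\Lambda_L$. Each class contains a path from $\Lambda_L$ to the complement of $\Lambda_{2L}$, so its projection meets every circuit. Every point of a circuit is within distance $r$ of the projection of some class. Hence, near each circuit, the two classes are joined by a path in $G$ of length at most $\kappa(2r+1)$.

These paths lie in $\Lambda_{4L}$ and are disjoint for different circuits. Each is $s'$-open with conditional probability at least $L^{-1/4}$. The probability that for some splitting none of them is $s'$-open is therefore at most $2^{C}\exp(-mL^{-1/4}/4)$. If there is no such splitting, (ii) holds.
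\end{proof}

\subsection{Construction of moves}

Fix $s\in(p_c,q)$. For $k\geq1$ put
\[
\ell_k=\lceil k^{1/100}\rceil,\qquad X_k=30\sum_{j<k}\ell_j.
\]
Let $H_k$ be the set of vertices within graph distance $\kappa$ of $\{x\geq X_k\}$. These sets decrease with $k$. The vertices of $\partial H_k$ are called the \emph{ports of stage $k$}. They satisfy $X_k-\kappa-1\leq x<X_k$, and by translation invariance there is one at every height $y$. From now on $k$ is large, so that a port has only one stage. For a port $v$ of stage $k$, let
\[
Q(v)=\{u\in H_k:\ x(u)\leq X_k+5\ell_k,\ |y(u)-y(v)|\leq10\ell_k\}.
\]

\begin{definition}
A port $v$ of stage $k$ is \emph{$\xi$-ready} if the breadth-first exploration in $Q(v)$ with root $v$, sequence $\xi$ and threshold $s$ attaches a vertex with $x=X_k+5\ell_k$.
\end{definition}

This event depends only on the labels in $Q(v)$, and on the first $|Q(v)|\leq\ell_k^3$ digits of $\xi$.

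\begin{lemma}\label{lem:ready}
For large $k$ and every $\xi$, each port of stage $k$ is $\xi$-ready with probability at least $c/\ell_k$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:coupling}, we may work with ordinary $s$-open paths. Write $\ell=\ell_k$ and $X=X_k$, and pick $s_0\in(p_c,s)$. Chain $(s_0,s,\ell)$-good points along $[X-\ell,X+6\ell]\times\{0\}$. By Lemma \ref{lem:good}, with probability at least $1/2$ an $s$-open path joins $\{x=X\}$ to $\{x=X+5\ell\}$ inside $\{X\leq x\leq X+5\ell,\ |y|\leq4\ell\}$. So some fixed vertex $u$ with $x(u)=X$ starts such a path with probability at least $c/\ell$.

Given a port $v$, translate vertically so that $y(u)=y(v)$. The translated paths lie in $Q(v)$. By the definitions of $\kappa$ and $H_k$, a path of bounded length in $H_k$ joins a neighbor of $v$ to $u$. By Harris' inequality, requiring this path to be $s$-open costs only a constant factor.
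\end{proof}

Write $\xi^{(t)}=(\xi_{t+1},\xi_{t+2},\dots)$.

\begin{definition}
Let $v$ be a port of stage $k$, and $\ell=\ell_k$. A \emph{$\xi$-move} from $v$ of duration $t$ is a self-avoiding path from $v$ that reads $\xi_1,\dots,\xi_t$, has all its other vertices in $H_k\setminus H_{k+1}$, and ends at a $\xi^{(t)}$-ready port $v'$ of stage $k+1$. The move is
\begin{itemize}
\item \emph{fast} if $t\leq\ell^5$, and \emph{slow} if $2\ell^5\leq t\leq\ell^8$,
\item \emph{up} if $1\leq y(v')-y(v)\leq\ell^4$, and \emph{down} if $1\leq y(v)-y(v')\leq\ell^4$.
\end{itemize}
The port $v$ is \emph{$\xi$-defective} if it is $\xi$-ready, but one of the four combinations of speed and direction is not realized by any $\xi$-move from $v$.
\end{definition}

This event depends only on the labels in $\Lambda_{\ell^9}(\pi(v))$, and on the first $\ell^9$ digits of $\xi$. In particular, it does not depend on how a path arrived at $v$.

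\begin{lemma}\label{lem:move}
For large $k$ and every $\xi$, each port of stage $k$ is $\xi$-defective with probability at most $\exp(-\ell_k^{\,c})$.
\end{lemma}

\begin{proof}
Write $\ell=\ell_k$, and shift coordinates so that $X_k=0$ and $y(v)=0$. We treat the two speeds separately, taking $h=100\ell^3$ for fast moves and $h=\ell^6$ for slow ones. Let $\Gamma\subset\Z^2$ consist of the polygonal line
\[
(5\ell,-10\ell)\to(5\ell,h)\to(15\ell,h)\to(15\ell,-100\ell^3)
\]
and the \emph{teeth} $[15\ell,31\ell]\times\{100j\ell\}$, for $1\leq|j|\leq\ell^2$. Put
\[
D=\Big(Q(v)\cup\bigcup_{z\in\Gamma}\Lambda_{4\ell}(z)\Big)\setminus H_{k+1}\ \subset\ H_k\setminus H_{k+1}.
\]
Every self-avoiding path from $v$ through $D$ to a port of stage $k+1$ has a duration in the required range. In the fast case, this is because $|D|\leq C\ell^4$. In the slow case $|D|\leq C\ell^7$, and the path must cross $\{x=10\ell\}$, which it can do only at a height of at least $\ell^6-4\ell$.

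Run the exploration that decides whether $v$ is $\xi$-ready. Then attach all examined vertices with $\widetilde U\leq q$, and continue in $D$ with threshold $q$ for as long as possible. The final tree contains every vertex that can be reached from $v$ through vertices of $D$ with $\widetilde U\leq q$. Let $\mathcal E$ be the event that, for each $j$ with $1\leq|j|\leq\ell^2$, the tree contains a port $v_j$ of stage $k+1$ with $|y(v_j)-100j\ell|\leq4\ell$.

Suppose that $v$ is $\xi$-ready, and that all points of $\Gamma$ are $(s,q,\ell)$-good for the labels $\widetilde U$. The first part of the exploration has then reached a vertex $u$ with $\pi(u)\in\Gamma$ that is large for $\widetilde U$. Chain along $\Gamma$ from $\pi(u)$ to the tip of tooth $j$. This gives a path with $\widetilde U\leq q$ from $u$ to $\{x\geq30\ell\}\subset H_{k+1}$. Stopped just before it first enters $H_{k+1}$, the path lies in $D$ and ends at a port $v_j$ as required. By Lemmas \ref{lem:coupling} and \ref{lem:good},
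\[
\PP(v\text{ is $\xi$-ready and $\mathcal E$ fails})\leq|\Gamma|\,e^{-\ell^c}.
\]

Now condition on the labels $U$ outside $H_{k+1}$, which determine the tree. On $\mathcal E$, choose the ports $v_j$ by a fixed rule, and let $t_j$ be their depths. Since $\ell_{k+1}\leq2\ell$, the sets $Q(v_j)\subset H_{k+1}$ are disjoint. So the events $\{v_j\text{ is }\xi^{(t_j)}\text{-ready}\}$ are conditionally independent, and each has probability at least $c/\ell$ by Lemma \ref{lem:ready}. Except with probability at most $2(1-c/\ell)^{\ell^2}$, one of them occurs with $j>0$ and one with $j<0$. The two corresponding branches are an up move and a down move.
\end{proof}

\subsection{End of the proof}

We first pass from one sequence to all sequences. Below, $K$ and $K_0$ denote powers of $2$.

\begin{lemma}\label{lem:sparse}
Almost surely, there is $K_0$ such that the following hold for all $\xi\in\Xi$.
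\begin{itemize}
\item[(i)] For every $k\geq K_0$ and every integer $y_0\in[0,k]$, some port $v$ of stage $k$ with $|y(v)-y_0|\leq\ell_k^7$ is $\xi$-ready.
\item[(ii)] For every $K\geq K_0$, at most $\ell_{2K}^{28}$ of the ports with stage in $[K,2K)$ and $|y|\leq3K$ are $\xi$-defective.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), write $\ell=\ell_k$, and take a port at each height $y_0+100j\ell$, $1\leq j\leq\ell^5$. Their sets $Q(\cdot)$ are disjoint. By Lemma \ref{lem:ready}, (i) fails at stage $k$ with probability at most $(k+1)2^{\ell^3}(1-c/\ell)^{\ell^5}$, which is summable in $k$.

For (ii), write $\ell=\ell_{2K}$, so that $\ell/2\leq\ell_k\leq\ell$ for the stages concerned. There are at most $CK^2$ ports to consider. Among any $\ell^{28}$ of them, we can find $\ell^9$ whose projections are at mutual distances greater than $2\ell^9$. For a fixed $\xi$, such ports are defective independently. Only $\ell^9$ digits of $\xi$ matter. By Lemma \ref{lem:move}, (ii) fails for a given large $K$ with probability at most
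\[
2^{\ell^9}\big(CK^2e^{-(\ell/2)^c}\big)^{\ell^9}\leq2^{-\ell^9}.
\]
The Borel--Cantelli lemma gives both claims.
\end{proof}

Fix labels for which Lemma \ref{lem:sparse} holds. We may increase $K_0$ as needed. Put
\[
T_k=\sum_{j<k}\ell_j^5,\qquad N=2T_{K_0}.
\]
Let $\xi\in\Xi$. For each slope $\lambda\in[0,1]$ and each pace $\sigma\in[1,2]$, we try to construct ports $v_k$ of stage $k$ and times $t_k\geq0$ such that $v_k$ is $\xi^{(t_k)}$-ready and
\begin{equation}\label{eq:track}
|y(v_k)-\lambda k|\leq\ell_k^8,\qquad|t_k+N-\sigma T_k|\leq\ell_k^8.
\end{equation}

We start at the least $k_0$ with $\sigma T_{k_0}\geq N$, which satisfies $k_0\geq K_0$. Put $t_{k_0}=0$, and take $v_{k_0}$ from Lemma \ref{lem:sparse}(i) with $y_0=\lfloor\lambda k_0\rfloor$. Then \eqref{eq:track} holds for $k_0$.

Suppose that $v_k$ and $t_k$ have been constructed. If $v_k$ is $\xi^{(t_k)}$-defective, the construction stops. Otherwise we make a $\xi^{(t_k)}$-move from $v_k$ that is
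\begin{itemize}
\item up if $y(v_k)\leq\lambda k$, and down otherwise,
\item slow if $t_k+N\leq\sigma T_k$, and fast otherwise.
\end{itemize}
Let $v_{k+1}$ be its endpoint and $t_{k+1}-t_k$ its duration. Each of the two differences in \eqref{eq:track} changes by at most $\ell_k^8$. It does not decrease if it was nonpositive, and it does not increase if it was positive. Hence \eqref{eq:track} holds for $k+1$.

Different moves use the disjoint sets $H_k\setminus H_{k+1}$. If the construction never stops, their concatenation is therefore a self-avoiding path that reads $\xi$. It remains to find one pair $(\lambda,\sigma)$ for which this happens.

Suppose that the construction stops at a stage $k\in[K,2K)$, and write $\ell=\ell_{2K}$. By \eqref{eq:track}, we have $0\leq t_k<5K\ell^5$ and $|y(v_k)|\leq3K$. For each possible value $t$ of $t_k$, Lemma \ref{lem:sparse}(ii) applied to $\xi^{(t)}$ leaves at most $\ell^{28}$ possibilities for $v_k$. This list of pairs $(t_k,v_k)$ does not depend on $(\lambda,\sigma)$. Each pair determines $k$, and by \eqref{eq:track} it confines $(\lambda,\sigma)$ to a rectangle of area
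\[
\frac{2\ell^8}{k}\cdot\frac{2\ell^8}{T_k}\leq\frac{4\ell^{16}}{K^2}.
\]
So the pairs $(\lambda,\sigma)$ for which the construction stops are covered by rectangles of total area at most
\[
\sum_{K=K_0,2K_0,4K_0,\dots}\frac{20\,\ell_{2K}^{49}}{K}\leq CK_0^{-1/2}<1,
\]
if $K_0$ is large. They do not cover $[0,1]\times[1,2]$, so $\xi\in S_\infty$. Since $\xi$ was arbitrary, Theorem \ref{thm:main} is proved. \qed

\section{Proof of Theorem \ref{thm:single}}

We place stripes in a plane through the origin. They lead every word to many vertices of the plane, from which Lemma \ref{lem:cubic} takes over in a half-space.

Let $\mathbb H=\{v\in\Z^d:v_3\geq1\}$. Form a graph $G'$ from $\mathbb H$ by attaching each vertex $v$ with $v_3=0$ as a leaf to $v+e_3$. By \cite{GM}, $p_c(\mathbb H)=p_c(\Z^d)$, so $G'$ has this threshold too. Condition \eqref{eq:U} holds, because every vertex of $\mathbb H$ lies on the bottom face of a translate of $\mathbb H$ contained in $\mathbb H$. For finite $W$ in $G'$, the Loomis--Whitney inequality gives $|\partial W|\geq|W\cap\mathbb H|^{1-1/d}$, and we also have $|W|\leq2|W\cap\mathbb H|+|\partial W|$. Thus Lemma \ref{lem:cubic} applies to $G'$. A set $F$ of leaves has $\Phi(F)\geq|F|$, since the rays from $F$ in direction $e_3$ are disjoint.

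Fix $n$. Let $\mathcal S$ be the event that $\omega_v\equiv v_1\pmod2$ for all $v$ in
\[
R=[0,n]\times[-n,n]\times\{0\}^{d-2}.
\]
Given $w\in\{0,1\}^n$, split $(0,w_1,\dots,w_n)$ into maximal runs, of lengths $r_0,r_1,\dots$. Consider the paths from the origin that take $r_j-1$ steps in the column $v_1=j$, either all equal to $e_2$ or all equal to $-e_2$, and pass to the next column by a step $e_1$. They are self-avoiding, they stay in $R$, and on $\mathcal S$ they read $w$. Let $F_w$ be the set of vertices that they visit. For each $f\in F_w$, choose one of these paths through $f$, and let $u_f$ be the part of $w$ that remains to be read after $f$.

Let $k$ be the number of runs of length at least $2$. After the $i$-th such run, the height $\sum_j\pm(r_j-1)$ can take at least $i+1$ values. Different runs use different columns, so $|F_w|\geq k^2/2$. Clearly also $|F_w|\geq n$. On the other hand, $w$ is determined by the first and last indices of these $k$ runs, so at most $(n+1)^{2k}$ words have a given $k$.

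Let $\mathcal A$ be the event that, for all $w\in\{0,1\}^n$ and $\xi\in\Xi$, there is $f\in F_w$ from which $u_f\xi$ is embedded in $G'$. By Lemma \ref{lem:cubic},
\[
\PP_p(\mathcal A^c)\leq\sum_{k=0}^n(n+1)^{2k}\,Ce^{-c(n+k^2)}\leq C(n+1)\,e^{C\log^2(n+1)-cn}.
\]
Choose $n$ so that this is less than $1$. An infinite self-avoiding path in $G'$ visits no leaf after its first vertex. Hence $\mathcal A$ depends only on the states in $\mathbb H$, and is independent of $\mathcal S$. On $\mathcal A\cap\mathcal S$, every sequence $w\xi$ is read by going from $0$ to a suitable $f$ inside $R$ and then continuing in $\mathbb H$. Therefore
\[
\PP_p(S_0=\Xi)\geq\PP_p(\mathcal A)\,\PP_p(\mathcal S)>0.
\]
The second assertion follows by ergodicity. \qed

\section{Proof of Theorem \ref{thm:counter}}

We construct a graph whose cut vertices can be reached only during disjoint intervals of time.

Fix an integer $D>\eps^{-2}$. Let $J(L)$ consist of two copies of the $D$-ary tree of depth $L$, with corresponding leaves identified. Its two roots, called terminals, are at distance $2L$. Under $\PP_\eps$, both copies of a vertex of the tree are open with probability at least $\eps^2$, independently for different vertices. Comparison with a supercritical branching process shows that an open path joins the terminals with probability at least some $\alpha>0$ that does not depend on $L$.

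Fix an integer $b>1/\alpha$, and list the vertices of the infinite $b$-ary tree in breadth-first order as $v_0,v_1,\dots$. For $i\geq1$, replace the edge between $v_i$ and its parent by a copy $J_i$ of $J(L_i)$ with these two vertices as terminals. The depths are defined recursively by
\[
n_0=0,\qquad L_i=n_{i-1}+i,\qquad G_i=J_1\cup\dots\cup J_i,\qquad n_i=|G_i|.
\]
The resulting graph $G$ has degrees at most $(b+1)D$. Given that $v_0$ is open, the vertices $v_i$ in its cluster dominate, under $\PP_\eps$, a branching process with mean $b\alpha>1$. So $p_c(G)\leq\eps$.

Given any configuration $\omega$, define
\[
\xi_t=1-\omega_{v_i}\qquad\text{for }n_{i-1}<t\leq n_i.
\]
Consider an infinite self-avoiding path, starting in $G_m$ say. It visits infinitely many of the $v_i$, since each $J_i$ is finite. Suppose that it visits $v_i$ at time $t$, where $i>m$. Each component of $G\setminus G_i$ is attached to $G_i$ through a single vertex, so the path stays in $G_i$ until time $t$. It must also have crossed $J_i$. Thus $n_{i-1}<2L_i\leq t\leq n_i$, and $\omega_{v_i}\neq\xi_t$.

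Every sequence in $S_\infty$ therefore differs from $\xi$ in infinitely many places. Since $n_i-n_{i-1}\to\infty$, we can make $\xi$ $M$-stretched by changing finitely many digits, and the resulting sequence is not in $S_\infty$. \qed

\section{Proof of Lemma \ref{lem:sharp}}\label{sec:sharp}

The argument of this section is that of \cite{DERST}, whose last step builds on \cite{H}. The main change is that each vertex is sprinkled once for each of its neighbors, because a closed vertex may be approached several times.

Let $\Delta$ bound the degrees. For finite $T\subset V$, let $\Psi(T)$ be the number of vertices of $\partial T$ that lie in an infinite open cluster of $G\setminus T$.

\begin{lemma}\label{lem:touch}
Assume \eqref{eq:U}, and let $s\in(p_c,1)$ and $\eps\in(0,1)$. There is $\gamma>0$ such that for all finite $T$ and all integers $0\leq t\leq\gamma\Phi(T)$,
\[
\PP_s(\Psi(T)\geq t)\geq(1-\eps)^t.
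\]
\end{lemma}

\begin{proof}
We may assume that $t\geq1$. Choose $s_0\in(p_c,s)$ and $\eta\in(0,s_0)$ with $s_0+(\Delta+1)\eta\leq s$. Define $\alpha\in(0,1)$ by $1-\eta=(1-s_0)^\alpha$, and pick $\delta>0$ with $2\delta+\delta^\alpha\leq\eps$. By \eqref{eq:U}, there is $r$ such that every ball $B_r(v)$ meets an infinite open cluster with $\PP_{s_0}$-probability at least $1-\delta^2$. Let $b=\sup_v|B_{r+1}(v)|$, choose $m$ with $(1-\eta^b)^m\leq\delta$, and put $\gamma=1/(2b(bm+1))$.

Take independent Bernoulli variables $\omega_v$ of mean $s_0$, $\zeta_v$ of mean $\eta$, and $\chi_{uv}$ of mean $\eta$, the last for each ordered pair of neighbors. Call $v$ \emph{open} if $\omega_v=1$, or $\zeta_v=1$, or $\chi_{uv}=1$ for some $u$. This is an independent percolation dominated by $\PP_s$.

Fix a finite $\Lambda\supset\overline T$. Starting from $K=V\setminus\Lambda$, we enlarge a set $K\subset V\setminus T$ in rounds, keeping two properties:
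\begin{itemize}
\item every vertex of $K\cap\Lambda$ is open, and is joined to $V\setminus\Lambda$ inside $K$;
\item $\omega$ has been revealed only in $\overline K$, $\chi_{uv}$ only for $u\in K$, and $\zeta$ only in the balls selected so far.
\end{itemize}
We stop when $|K\cap\partial T|\geq t$ or when a round fails. Each round will select $m$ balls of size at most $b$. It will succeed with conditional probability at least $1-\eps$, and a success will increase $|K\cap\partial T|$. At most $t$ rounds are then needed, and letting $\Lambda\uparrow V$ proves the lemma.

\emph{Selection of the balls.} Regard the current $K$ as fixed, and let $O=V\setminus(T\cup\overline K)$, a finite set. For $B\subset V\setminus T$, let $\C(B)$ consist of $B$ and all vertices reached from $B$ through vertices of $O$ with $\omega=1$. Consider the events
\begin{align*}
\mathcal L(B)&=\{\C(B)\text{ meets }\partial T\setminus K\},\\
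\mathcal R(B)&=\{B\cap\overline K\neq\emptyset\}\cup\{\C(B)\text{ has a neighbor }v\in\partial K\setminus T\text{ with }\omega_v=1\}.
\end{align*}
Both are increasing in $\omega$ and in $B$. We compute their probabilities under the unconditioned measure $\PP_{s_0}$.

Let $B'_r(v)$ denote a ball in $G\setminus T$. We claim that if $B=B'_r(v)$ avoids $K\cap\partial T$, then
\[
\PP_{s_0}(\mathcal L(B)\cup\mathcal R(B))\geq1-\delta^2.
\]
If $B$ meets $\partial T$ or $\overline K$, one of the two events is certain. Otherwise $B=B_r(v)\subset O$. An infinite path from $B$ with $\omega=1$ then first leaves $O$ either in $T$, which gives $\mathcal L(B)$, or in $\partial K\setminus T$, which gives $\mathcal R(B)$. This proves the claim. By Harris' inequality, one of the two events has probability at least $1-\delta$.

Let $A$ be the union of $K\cap\partial T$ and all balls selected so far. The $(r+1)$-neighborhood of $A$ has at most $b(bm+1)t<\Phi(T)$ vertices, so it is avoided by some path in $G\setminus T$ from $\partial T$ to $V\setminus\Lambda$. The claim applies at every vertex $v$ of this path. At the first vertex $\mathcal L(B'_r(v))$ is certain, and at the last $\mathcal R(B'_r(v))$ is certain. Hence there are two consecutive vertices $v,v'$ such that $\mathcal L(B'_r(v))$ and $\mathcal R(B'_r(v'))$ both have probability at least $1-\delta$. The ball $B=B'_{r+1}(v)$ is disjoint from $A$ and satisfies
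\begin{equation}\label{eq:mid}
\PP_{s_0}(\mathcal L(B))\geq1-\delta,\qquad\PP_{s_0}(\mathcal R(B))\geq1-\delta.
\end{equation}
We select it, and repeat until we have $m$ new balls.

\emph{Outcome of the round.} Reveal $\zeta$ on these balls. Except with probability $\delta$, we have $\zeta\equiv1$ on one of them. Call the first such ball $B$, and explore $\C(B)$. Since $\omega$ was unrevealed in $O$, the event $\mathcal L(B)$ fails with probability at most $\delta$. If $B$ meets $\overline K$, we add $\C(B)$ to $K$.

Otherwise $\C(B)\subset O$. Let $Y$ be the number of vertices of $\partial K\setminus T$ adjacent to $\C(B)$. By \eqref{eq:mid}, $\mathbb E[(1-s_0)^Y]\leq\delta$, so Jensen's inequality gives $\mathbb E[(1-\eta)^Y]\leq\delta^\alpha$. Reveal $\chi_{uv}$ for $u\in\C(B)$. Except with probability $\delta^\alpha$, we find $\chi_{uv}=1$ for some $v\in\partial K\setminus T$. We then add $\C(B)$ and this $v$ to $K$.

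The round fails if one of these three exceptions occurs, which has probability at most $2\delta+\delta^\alpha\leq\eps$. Otherwise both properties of $K$ are preserved, and $|K\cap\partial T|$ has increased.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sharp}]
Pick $s_1\in(p_c,s)$. Write the configuration as $\max(\omega,\zeta)$, where $\omega$ and $\zeta$ are independent percolations with parameters $s_1$ and $\eta$, and $(1-s_1)(1-\eta)=1-s$. Take $\gamma$ from Lemma \ref{lem:touch}, applied with $s_1$ and with $(1-\eps)^\Delta=1-\eta/2$. Put $t=\lfloor\gamma h/\Delta\rfloor$. Let $I$ be the set of vertices outside $F$ that have a neighbor in an infinite $\omega$-cluster of $G\setminus F$, and let
\[
\mathcal E=\{|\C_F|<\infty,\ |\partial\C_F\cap I|\geq t\}.
\]

For finite $W$, the event $\{\C_F=W\}$ depends only on the states in $\overline W$. The variable $\Psi(\overline W)$, computed for $\omega$, depends only on the states outside $\overline W$. If $\C_F=W$ and $\Psi(\overline W)\geq\Delta t$, then $\mathcal E$ occurs. Summing over $W$ with $\Phi(W)\geq h$, Lemma \ref{lem:touch} gives
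\[
\PP(\mathcal E)\geq(1-\eta/2)^t\ \PP_s\big(|\C_F|<\infty,\ \Phi(\C_F)\geq h\big).
\]

Now let $\C'$ be the cluster of $F$ in $G\setminus I$. It is determined by $\omega$ and by the values of $\zeta$ outside $I$. If $\C_F$ is finite, it avoids $I$ and so equals $\C'$. On $\mathcal E$, the set $\partial\C'\cap I$ thus has at least $t$ vertices, and $\zeta$ vanishes on all of them. Hence $\PP(\mathcal E)\leq(1-\eta)^t$. Comparing the two bounds,
\[
\PP_s\big(|\C_F|<\infty,\ \Phi(\C_F)\geq h\big)\leq\Big(\frac{1-\eta}{1-\eta/2}\Big)^{t}\leq Ce^{-ch}.\qedhere
\]
\end{proof}

\end{document}
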